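# Analysis of the Bulk Energy of Nematic Equilibria with Line Defects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study critical points of the Landau–de Gennes energy, and of Ginzburg–Landau energies with an arbitrary nondegenerate well, in dimension three and higher. For a range of energies that includes the logarithmic regime of line defects, we prove that the bulk energy is at most $(\frac12+o(1))/|\log\varepsilon|$ times the total energy. The constant $\frac12$ is optimal. In particular, every equilibrium with logarithmic energy has locally bounded bulk energy. No minimality or stability is assumed. In dimension three the estimate holds up to the boundary and extends to approximate solutions and to the gradient flow.

## 1 Introduction

We consider maps $u:\Omega\to\mathbb R^k$ on an open set $\Omega\subset\mathbb R^n$, $n\ge3$, and the energy

$$E_\varepsilon(u)=\int_\Omega e_\varepsilon(u),\qquad e_\varepsilon(u)=\tfrac12|\nabla u|^2+\varepsilon^{-2}f(u),$$

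where $f\ge 0$ is a bulk energy density. Its equilibria are the solutions of

$$\Delta u=\varepsilon^{-2}\nabla f(u).\tag{1.1}$$

The main example is the one-constant Landau–de Gennes model of a nematic liquid crystal. There $n=3$, the unknown $u=Q$ is a symmetric traceless $3\times3$ matrix, and

$$f(Q)=\mathfrak d-\tfrac{\mathfrak a}{2}\operatorname{tr}Q^2-\tfrac{\mathfrak b}{3}\operatorname{tr}Q^3+\tfrac{\mathfrak c}{4}(\operatorname{tr}Q^2)^2,\tag{1.2}$$

with $\mathfrak a,\mathfrak b,\mathfrak c>0$ and $\min f=0$. The well $\{f=0\}$ is a projective plane. Disclination lines appear in the regime

$$E_\varepsilon(u_\varepsilon)\le M|\log\varepsilon|.\tag{1.3}$$

Our aim is to decide whether all equilibria in this regime satisfy

$$\varepsilon^{-2}\int f(u_\varepsilon)\le C\tag{1.4}$$

with $C$ independent of $\varepsilon$. This estimate says that the divergent part of the energy is purely elastic. In three dimensions it also says that the defect cores occupy no more volume than a tube of radius $\varepsilon$ and bounded length.

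For $n\ge3$, bounds of this type are known when the well is a circle, and for minimizers of the Landau–de Gennes energy. To our knowledge the question has remained open for general equilibria. We answer it affirmatively for every nondegenerate well and find the best constant.

### 1.1 Definitions and Structural Assumptions

We assume throughout that

$$\begin{cases}
\text{i) } f\in C^\infty(\mathbb R^k)\text{ and } f\ge0,\\
\text{ii) }\mathcal N=\{f=0\}\text{ is a nonempty finite disjoint union of compact smooth submanifolds without boundary,}\\
\text{iii) }\nabla^2f\text{ is positive definite on each normal space of }\mathcal N.
\end{cases}\tag{1.5}$$

The components of $\mathcal N$ may have different dimensions and may be points. The conditions hold for (1.2) (see [C]), for the Ginzburg–Landau potential $\frac14(1-|u|^2)^2$, and for the Chern–Simons–Higgs potential $|u|^2(1-|u|^2)^2$.

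We work with maps satisfying $|u|\le M$. For solutions in these three examples, such a bound follows from the maximum principle when the data are bounded.

We write

$$m=n-2,\qquad \Lambda=|\log\varepsilon|,\qquad \Omega_\varepsilon=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>1/\Lambda\}.$$

The energy measure and the bulk measure of $u$ are

$$\mu_\varepsilon=e_\varepsilon(u)\,dx,\qquad \zeta_\varepsilon=\varepsilon^{-2}f(u)\,dx,$$

both extended by zero outside $\Omega$. If $\partial\Omega$ is smooth, we set

$$E_\varepsilon(u;\partial\Omega)=\int_{\partial\Omega}\big(\tfrac12|\nabla_{\rm tan}u|^2+\varepsilon^{-2}f(u)\big).$$

### 1.2 Main Results

**Theorem A.** *Let $n\ge3$, $\delta\in(0,1)$ and $M>0$. There are $\gamma=\gamma(n,\delta)>0$ and $\varepsilon_0=\varepsilon_0(n,\delta,f,M)>0$ with the following property. If $\varepsilon<\varepsilon_0$ and $u$ solves (1.1) in $\Omega$ with $|u|\le M$ and $E_\varepsilon(u)\le\exp(\Lambda^\gamma)$, then*

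$$\varepsilon^{-2}\int_{\Omega_\varepsilon}f(u)\le\frac{1+\delta}{2}\,\frac{E_\varepsilon(u)}{|\log\varepsilon|}.$$

The energy hypothesis allows any power of $|\log\varepsilon|$. In the regime (1.3) we obtain the following.

**Corollary A.** *Let $u_\varepsilon$ satisfy (1.1), (1.3) and $|u_\varepsilon|\le M$, and let $\Omega'\Subset\Omega$. For small $\varepsilon$ the following hold, with constants independent of $\varepsilon$.*

*i) The bound (1.4) holds on $\Omega'$. If $\mu_\varepsilon/\Lambda\rightharpoonup\mu_*$ and $\zeta_\varepsilon\rightharpoonup\zeta_*$ in $\Omega$ along a sequence, then $2\zeta_*\le\mu_*$.*

*ii) For $t>0$, the set $\{x\in\Omega':\operatorname{dist}(u_\varepsilon(x),\mathcal N)\ge t\}$ is covered by $C(t)\varepsilon^{2-n}$ balls of radius $\varepsilon$.*

*iii) If $\Phi\in C^2(\mathbb R^k)$ is constant on $\mathcal N$, then $\int_{\Omega'}|\nabla(\Phi\circ u_\varepsilon)|^2\le C$. In particular, for (1.2) the invariants $|Q_\varepsilon|^2$ and $\det Q_\varepsilon$ are bounded in $W^{1,2}(\Omega')$.*

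In dimension three the estimate is global, and the equation need only hold approximately.

**Theorem B.** *Let $\Omega\subset\mathbb R^3$ be bounded and smooth, and let $\delta\in(0,1)$ and $M>0$. There are $\gamma=\gamma(\delta)>0$ and $\varepsilon_0=\varepsilon_0(\delta,f,M,\Omega)>0$ with the following property. Let $\varepsilon<\varepsilon_0$, and let $u\in W^{2,2}(\Omega;\mathbb R^k)$ satisfy $|u|\le M$ in $\Omega$ and $\varepsilon|\nabla_{\rm tan}u|\le M$ on $\partial\Omega$. Set $g=\Delta u-\varepsilon^{-2}\nabla f(u)$. If*

$$E_\varepsilon(u)+E_\varepsilon(u;\partial\Omega)+\int_\Omega|g|^2\le\exp(\Lambda^\gamma),\tag{1.6}$$

*then*

$$\varepsilon^{-2}\int_\Omega f(u)\le\frac{(1+\delta)E_\varepsilon(u)+1}{2|\log\varepsilon|}.$$

The usual boundary data with finitely many point defects are smooth maps $u^0_\varepsilon$ satisfying

$$|u_\varepsilon^0|+\varepsilon|\nabla_{\rm tan}u_\varepsilon^0|\le M,\qquad E_\varepsilon(u_\varepsilon^0;\partial\Omega)\le M|\log\varepsilon|.\tag{1.7}$$

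**Corollary B.** *Let $\Omega\subset\mathbb R^3$ be bounded and smooth and assume (1.7). Consider maps with $|u_\varepsilon|\le M$ and boundary values $u^0_\varepsilon$.*

*i) For small $\varepsilon$, every solution of (1.1) and (1.3) satisfies (1.4) on all of $\Omega$. If $\Omega$ is strictly star-shaped, this holds for every solution of (1.1), without assuming (1.3).*

*ii) If $u_\varepsilon$ is a classical solution of $\partial_tu=\Delta u-\varepsilon^{-2}\nabla f(u)$ whose initial value satisfies (1.3), then for each $t_0>0$*

$$\limsup_{\varepsilon\to0}\ \varepsilon^{-2}\int_0^{t_0}\!\!\int_\Omega f(u_\varepsilon)\le \tfrac12Mt_0 .$$

The constant $\frac12$ in Theorems A and B cannot be lowered. Let $U$ be the planar degree one vortex for $f=\frac14(1-|u|^2)^2$. It has $\int_{\mathbb R^2}f(U)=\pi/2$ by [BMR], and its energy on a disk of radius $R$ is $\pi\log R+O(1)$. Hence $U(x_1/\varepsilon,x_2/\varepsilon)$ gives asymptotic equality on the unit ball.

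Some restriction on the energy is also needed. The solution $\tanh(x_1/(\sqrt2\varepsilon))$ has energy of order $1/\varepsilon$, and half of it is bulk energy. We do not treat energies between $\exp(\Lambda^\gamma)$ and $1/\varepsilon$, or unequal elastic constants.

Our starting point is the planar analysis of Bauman, Park and Phillips [BPP], which builds on [BBH] and [dPF]. They prove (1.4) for all equilibria on a disk by a Pohozaev identity, a step that is insensitive to the shape of the well. They then deduce from (1.4) the smallness of the defect set and a gradient bound for a scalar order parameter, although their well is disconnected. We apply the same idea on disks normal to a defect line, and parts ii) and iii) of Corollary A are the analogues of their Corollary 3.3 and Lemma 3.5. For the planar Ginzburg–Landau equation, Sandier and Serfaty [SS, Chapter 5] bounded the bulk energy by $CE_\varepsilon/|\log\varepsilon|$ by summing Pohozaev identities over growing and merging disks.

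For $n\ge3$ a single Pohozaev identity gives only $O(|\log\varepsilon|)$, because the defect lines cross the boundary of the region of integration. For the complex Ginzburg–Landau equation, Bethuel, Brezis and Orlandi [BBO] bounded the bulk energy of the cores, and Bethuel, Orlandi and Smets [BOS] obtained interior bounds for the whole bulk energy. For the Landau–de Gennes model, Canevari [C] described the line defects of minimizers, and Fu, Wang and Wang [FWW] proved (1.4) for minimizers on compact subsets. Minimizers in higher dimensions are studied in [CFW].

These theories use a clearing-out property: a ball in which the energy is a small multiple of $|\log\varepsilon|$ contains no line defect (see also [LR]). Its proofs require a circle-valued well or a comparison map. For a general equilibrium, bulk energy can sit where the scaled energy is only of order one, as it does in a hedgehog. The scaled energy may then vary by a factor $|\log\varepsilon|$ across scales, and the monotonicity formula yields only $O(\log|\log\varepsilon|)$ in (1.4).

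The obstacle is that many weak lines may run side by side. A Pohozaev identity around one line is then charged to the energy of its neighbors, and the same energy may be charged on many scales. We show that the mean stress on a cube crossed by a nearly straight line is almost nonnegative. Such cubes enter the identity with the favorable sign. As a result, each point is charged on at most one range of scales, which gives both the bound and its constant.

Several tools come from elsewhere. The stresses of Section 2 are a form of the generalized varifolds of Ambrosio and Soner [AS]. The construction of a plane from small density drops follows Naber and Valtorta [NV1], and its improvement by harmonic approximation goes back to Allard [A]. Stationarity in the directions normal to an approximating submanifold is also central to the energy identity in [NV2]. The rays in Lemma 2.3 are in the spirit of the exterior cones of [EWW], and randomly shifted grids are standard in harmonic analysis.

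The paper has three further sections. Section 2 collects the properties of the stress tensor. In Section 3 we prove the results above, assuming an estimate for stresses, Proposition 3.1. Section 4 proves that estimate.

## 2 The Stress Tensor

**Definition 2.1.** A *stress* in a bounded open set $O\subset\mathbb R^n$ is a pair $(\mu,P)$, where $\mu$ is a finite Borel measure on $O$ and $P$ is a Borel field of nonnegative symmetric matrices with $\operatorname{tr}P\le2$, such that $T=I-P$ satisfies

$$\int T:\nabla X\,d\mu=0\qquad\text{for all }X\in C^1_c(O;\mathbb R^n).\tag{2.1}$$

We set $w=1-\frac12\operatorname{tr}P\ge0$ and call $\zeta=w\mu$ the *bulk measure* of the stress.

Thus $-I\le T\le I$ and $\operatorname{tr}T=m+2w$. For an affine $m$-plane $\Sigma$, let $\tau_\Sigma$ be the trace of $P$ over the directions of $\Sigma$. The trace of $T$ over the two normal directions is then $2w+\tau_\Sigma\ge0$.

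For $\overline{B_r(x)}\subset O$ we put $v=y-x$, $\varphi_r=(1-|v|^2/r^2)_+$ and

$$\Theta(x,r)=r^{-m}\int\varphi_r^2\,d\mu(y).$$

Whenever the balls involved lie in $O$,

$$\Theta(x,r)\le r^{-m}\mu(B_r(x))\le C\,\Theta(x,2r).\tag{2.2}$$

The rescaling $\mu\mapsto s^{-m}\mu(x+s\,\cdot)$ takes stresses to stresses and preserves $\Theta$ on corresponding balls.

**Lemma 2.2.** *The function $\Theta(x,r)$ is nondecreasing in $r$. Suppose $\overline{B_{8r}(x)}\subset O$, and let $v^\perp$ be the component of $v$ normal to an $m$-plane $\Sigma$. Then, with $C=C(n)$,*

$$\int_{B_r(x)}(w+r^{-2}v\cdot Pv)\,d\mu\le Cr^m\big(\Theta(x,4r)-\Theta(x,2r)\big),\tag{2.3}$$

$$\int_{B_r(x)}|v^\perp|^2d\mu\le Cr^2\int_{B_{2r}(x)}\tau_\Sigma\,d\mu+Cr^n\big(\Theta(x,8r)-\Theta(x,4r)\big).\tag{2.4}$$

*Proof.* Taking $X=\varphi_s^2v$ in (2.1) gives

$$s\,\partial_s\Theta(x,s)=s^{-m}\int\big(2\varphi_s^2w+4s^{-2}\varphi_s\,v\cdot Pv\big)d\mu .$$

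This proves monotonicity, and integrating over $2r<s<4r$ proves (2.3).

Taking $X=\varphi_{2r}^2v^\perp$ gives

$$\int\varphi_{2r}\big(|v^\perp|^2-v^\perp\cdot Pv\big)d\mu=r^2\int\varphi_{2r}^2(2w+\tau_\Sigma)\,d\mu .$$

Since $0\le P\le2I$, we have $|v^\perp\cdot Pv|\le\frac12|v^\perp|^2+v\cdot Pv$. Now (2.4) follows from (2.3) on $B_{2r}(x)$. $\square$

To a map $u$ we associate $P_{ij}=\partial_iu\cdot\partial_ju/e_\varepsilon(u)$, with $P=0$ where $e_\varepsilon(u)=0$. Then $w\mu_\varepsilon=\zeta_\varepsilon$. With $g=\Delta u-\varepsilon^{-2}\nabla f(u)$,

$$\sum_j\partial_j\big(e_\varepsilon(u)T_{ij}\big)=-g\cdot\partial_iu.\tag{2.5}$$

So $(\mu_\varepsilon,P)$ is a stress when $u$ solves (1.1). In dimension three, both $g$ and the forces exerted by the boundary can be balanced at little cost.

**Lemma 2.3.** *Assume the hypotheses of Theorem B and set $H=\exp(\Lambda^\gamma)$. Then $\int_{\partial\Omega}e_\varepsilon(u)\le C(\Omega)H$. Moreover, there is a vector measure $F$ with $|F|(\mathbb R^3)\le C(\Omega)H$ such that every ball $O\subset\mathbb R^3$ of radius $\ell$ carries a stress with*

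$$\mu\ge\mu_\varepsilon,\qquad\zeta=\zeta_\varepsilon,\qquad\mu(O)\le\mu_\varepsilon(O)+2\ell|F|(O).\tag{2.6}$$

*Proof.* Let $\nu$ be the exterior normal. By (2.5), for $X\in C^1_c(\mathbb R^3;\mathbb R^3)$,

$$\int T:\nabla X\,d\mu_\varepsilon=\int_\Omega g\cdot\partial_Xu+\int_{\partial\Omega}\big(e_\varepsilon(u)X\cdot\nu-\partial_\nu u\cdot\partial_Xu\big)=:\int X\cdot dF.\tag{2.7}$$

If $X=\nu$ on $\partial\Omega$, the boundary integral equals $E_\varepsilon(u;\partial\Omega)-\frac12\int_{\partial\Omega}|\partial_\nu u|^2$. Hence (1.6) gives $\int_{\partial\Omega}|\partial_\nu u|^2\le CH$, and both bounds follow.

Write $F=\mathbf t|F|$ with $|\mathbf t|=1$. On the ray $\{y+s\mathbf t(y):s>0\}$ take length measure and the matrix $P=I-\mathbf t\otimes\mathbf t$. This matrix has trace $2$, so the ray has no bulk measure. Also

$$\int_0^\infty\mathbf t\otimes\mathbf t:\nabla X(y+s\mathbf t)\,ds=-\mathbf t\cdot X(y).$$

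Integrate these rays over $y\in O$ with respect to $|F|$, add them to the measures $\mu_\varepsilon$ and $P\mu_\varepsilon$, and restrict to $O$. For $X$ supported in $O$, the new term cancels the right side of (2.7). Each ray has length at most $2\ell$ in $O$, which gives (2.6). $\square$

## 3 The Asymptotic Problem

In this section we assume the following estimate. It is proved in Section 4.

**Proposition 3.1.** *For $n\ge3$ and $\delta\in(0,1)$ there are $\gamma_0\in(0,1)$ and $L_0>0$ with the following property. Let $(\mu,P)$ be a stress in $O$, let $0<r<R$ and $\theta>0$, and let $Z$ be a Borel set such that*

$$B_{2R}(x)\subset O\quad\text{and}\quad\Theta(x,r)\ge\theta\qquad\text{for all }x\in Z.$$

*Set $L=\log(R/r)$ and $D=\log\big(1+R^{-m}\mu(O)/\theta\big)$. If $L\ge L_0$ and $D\le L^{\gamma_0}$, then*

$$2L\,\zeta(Z)\le(1+\delta)\,\mu(O).$$

We treat Theorems A and B together. Put $\gamma=\gamma_0/2$ and

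$$H=\exp(\Lambda^\gamma),\qquad \ell=H^{-2},\qquad R=\ell/\Lambda,\qquad r=\varepsilon\Lambda^2,\qquad\theta=\Lambda^{-4n-4}.$$

Let $O$ be a ball of radius $\ell$, and let $O_1$ be the concentric ball of radius $\ell-2R$.

For Theorem A we require $O\subset\Omega$, use the stress $(\mu_\varepsilon,P)$, and set $F=0$ and $\eta_\varepsilon=0$. For Theorem B the ball is arbitrary, we use the stress from Lemma 2.3, and we set

$$\eta_\varepsilon=\varepsilon^2|g|^2dx\llcorner\Omega+\varepsilon\,e_\varepsilon(u)\,\mathcal H^2\llcorner\partial\Omega .$$

In both cases (2.6) holds and $\eta_\varepsilon(\mathbb R^n)\le C\varepsilon H$. In this section $\varepsilon$ is small, and constants may depend on $n$, $f$, $M$ and, for Theorem B, on $\Omega$.

**Lemma 3.2.** *Let $Z=\{x\in O_1:\Theta(x,r)\ge\theta\}$. Then*

$$\zeta_\varepsilon(O_1\setminus Z)\le C\Lambda^{-2}\mu(O)+C\eta_\varepsilon(O).$$

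*Proof.* Let $x\in O_1\setminus Z$ and $y\in\Omega\cap B_{r/4}(x)$. Linear elliptic estimates for $u(y+\varepsilon\,\cdot)$ give

$$|u(\tilde y)-u(y)|\le C\big(|\tilde y-y|/\varepsilon\big)^{1/2}\qquad\text{for }\tilde y\in\Omega\cap B_\varepsilon(y).$$

Indeed, in Theorem A the rescaled map and its Laplacian are bounded. In Theorem B the rescaled map is bounded and has uniformly Lipschitz boundary values. Its Laplacian is locally bounded in $L^2$ because $\varepsilon\|g\|_{L^2}^2\le1$, and $W^{2,2}\subset C^{1/2}$ in dimension three.

By (1.5), $f(p)\ge c\operatorname{dist}(p,\mathcal N)^2$ for $|p|\le M$. Put $t=\operatorname{dist}(u(y),\mathcal N)$. The distance remains at least $t/2$ on $\Omega\cap B_{ct^2\varepsilon}(y)$, so

$$\zeta_\varepsilon(B_\varepsilon(y))\ge c\,t^{2n+2}\varepsilon^m.\tag{3.1}$$

On the other hand, monotonicity and (2.2) give

$$\Theta(y,2\varepsilon)\le\Theta(y,r/4)\le C\Theta(x,r)\le C\theta .$$

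Therefore $\operatorname{dist}(u,\mathcal N)\le C\Lambda^{-2}$ on $\Omega\cap B_{r/4}(x)$.

Near $\mathcal N$ let $\Xi(p)=p-\pi_{\mathcal N}(p)$, where $\pi_{\mathcal N}$ is the nearest point projection. On $\mathcal N$ the derivative of $\Xi$ is the normal projection. By (1.5), near $\mathcal N$ we therefore have

$$\nabla\Xi\ge-C|\Xi|I,\qquad\Xi\cdot\nabla f\ge cf,\qquad|\Xi|^2\le Cf.$$

Let $\psi$ be a cutoff function supported in $B_{r/4}(x)$ and equal to one on $B_{r/8}(x)$. Multiplying $\Delta u=\varepsilon^{-2}\nabla f(u)+g$ by $\psi^2\Xi(u)$ and integrating by parts gives

$$c\int\psi^2d\zeta_\varepsilon\le\int_\Omega|\Xi(u)|\big(C\psi^2|\nabla u|^2+2\psi|\nabla\psi||\nabla u|+\psi^2|g|\big)+\int_{\partial\Omega}\psi^2|\Xi(u)||\partial_\nu u|.$$

The last two terms occur only for Theorem B. We use $|\Xi(u)||\nabla u|\le C\varepsilon e_\varepsilon(u)$, and apply Young's inequality to the term containing $g$. Since $\varepsilon/r=\Lambda^{-2}$, we find

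$$\zeta_\varepsilon(B_{r/8}(x))\le C\Lambda^{-2}\mu(B_{r/4}(x))+C\eta_\varepsilon(B_{r/4}(x)).$$

Summing over a maximal $r/8$-separated subset of $O_1\setminus Z$ proves the lemma. $\square$

*Proof of Theorems A and B.* We have $L=\log(R/r)=(1-o(1))\Lambda$. Also $\mu(O)\le CH$, so $D\le C\Lambda^\gamma\le L^{\gamma_0}$. Proposition 3.1, Lemma 3.2 and (2.6) give

$$\zeta_\varepsilon(O_1)\le\frac{1+2\delta}{2\Lambda}\big(\mu_\varepsilon(O)+2\ell|F|(O)\big)+C\eta_\varepsilon(O).$$

We integrate with respect to the center of $O$. For Theorem A the center ranges over the $\ell$-neighborhood of $\Omega_\varepsilon$, which is allowed since $2\ell<1/\Lambda$. For Theorem B it ranges over $\mathbb R^3$. By Fubini's theorem,

$$(1-2/\Lambda)^n\,\zeta_\varepsilon(G)\le\frac{1+2\delta}{2\Lambda}\big(E_\varepsilon(u)+2\ell|F|(\mathbb R^n)\big)+C\eta_\varepsilon(\mathbb R^n),$$

where $G=\Omega_\varepsilon$ or $G=\Omega$ respectively. The terms containing $F$ and $\eta_\varepsilon$ vanish in Theorem A. In Theorem B they total at most $C/(\Lambda H)+C\varepsilon H=o(1/\Lambda)$. Replacing $\delta$ by $\delta/3$ proves both theorems. $\square$

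*Proof of Corollary A.* The bound in i) follows from Theorem A. Applying that theorem in an open set $G\Subset\Omega$ gives $2\zeta_*(G')\le\mu_*(\overline G)$ for every open $G'\Subset G$. By regularity of the measures, $2\zeta_*\le\mu_*$.

Part ii) follows from i) and (3.1), applied at the points of a maximal $\varepsilon$-separated subset.

For iii) we may assume $\Phi=0$ on $\mathcal N$. On compact subsets, i) and $|\nabla f|^2\le Cf$ give $\|\Delta u_\varepsilon\|_{L^2}\le C/\varepsilon$. Elliptic estimates, the bound on $|u_\varepsilon|$ and the Gagliardo–Nirenberg inequality then give $\|\nabla u_\varepsilon\|_{L^4}^2\le C/\varepsilon$. So $v=\Phi\circ u_\varepsilon$ satisfies $\|v\|_{L^2}\le C\varepsilon$ and $\|\Delta v\|_{L^2}\le C/\varepsilon$ locally. For a cutoff function $\psi$,

$$\int\psi|\nabla v|^2=-\int\psi v\Delta v+\tfrac12\int v^2\Delta\psi\le C.\qquad\square$$

*Proof of Corollary B.* The first assertion of i) is Theorem B with $g=0$. Suppose $x\cdot\nu\ge c>0$ on $\partial\Omega$, and take $X=x$ on $\overline\Omega$ in (2.7). The left side is at least $E_\varepsilon(u_\varepsilon)$. By Young's inequality the right side is at most $CE_\varepsilon(u_\varepsilon;\partial\Omega)$. Thus (1.3) holds with a larger constant.

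For ii), the energy identity bounds both $E_\varepsilon(u_\varepsilon(t))$ and $\int_0^{t_0}\!\int|\partial_tu_\varepsilon|^2$ by $M\Lambda$. The times at which $\int|\partial_tu_\varepsilon|^2>\Lambda^3$ have measure at most $M\Lambda^{-2}$, so they contribute at most $M^2/\Lambda$. At all other times Theorem B applies with $g=\partial_tu_\varepsilon$. Let $\varepsilon\to0$ and then $\delta\to0$. $\square$

## 4 The Pohozaev Identity

In this section we prove Proposition 3.1. The constants $C,c,c_0$ depend only on $n$. We may assume that $\delta$ is small. Fix an integer $A\ge4n/\delta$, let $K$ be an integer that is large depending on $n$, $\delta$ and $A$, and set

$$\kappa=1/K,\qquad q=\kappa^A,\qquad\lambda_*=(A-4n)\log K\ge(1-\delta)\log(1/q).$$

Cubes are half-open, with sides parallel to fixed axes. We call a cube $J$ *taut* if

$$\int_JT\,d\mu\ge-\kappa^n\mu(J)\,I$$

as quadratic forms. This property is invariant under rescaling.

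We first study one range of scales. In Lemmas 4.1–4.4, $(\mu,P)$ is a stress in $B_{2/q}=B_{2/q}(0)$ and $\theta>0$. Define

$$b(y)=\log\frac{\Theta(y,1/q)+\theta}{\Theta(y,q)+\theta},\qquad\sigma=\Theta(0,q),\qquad\mathcal E=\int_{B_4}b\,d\mu .$$

We assume that

$$\sigma\ge\theta,\qquad b(0)\le q^{2n+5},\tag{4.1}$$

$$\beta:=(\mathcal E/\sigma)^{1/2}\le q^{n+2}.\tag{4.2}$$

Condition (4.1) alone gives $\Theta(0,1/q)\le2\sigma$. By monotonicity and (2.2),

$$\mu(B_s)\ge\sigma s^m\quad(q\le s\le1),\qquad\mu(B_s(y))\le C\sigma s^m\quad(y\in B_{10},\ s\le100).\tag{4.3}$$

Since $1-1/a\le\log a$ and $\theta\le\sigma$, it also gives

$$\Theta(y,t)-\Theta(y,s)\le C\sigma\,b(y)\qquad(y\in B_4,\ q\le s\le t\le100).\tag{4.4}$$

**Lemma 4.1.** *There is an affine $m$-plane $\Sigma$ such that, with $y'=y-\pi_\Sigma(y)$ and $\tau=\tau_\Sigma$,*

$$\int_{B_5}(\tau+|y'|^2)\,d\mu\le C\mathcal E.\tag{4.5}$$

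*There is $c_0>0$ such that $|y'|\le2q$ for every $y\in B_4$ with $b(y)\le c_0$. Consequently*

$$\mu\big(B_4\cap\{|y'|>2q\}\big)\le C\mathcal E.\tag{4.6}$$

*Proof.* By (4.3) and Chebyshev's inequality, the set $\{x\in B_1:b(x)\le2\mathcal E/\sigma\}$ has measure at least $\sigma/2$. Also by (4.3), the $s$-neighborhood of any $(m-1)$-plane has measure at most $C\sigma s$ in $B_1$. We can therefore choose $x_0,\dots,x_m$ in this set, each at distance at least $c$ from the affine span of its predecessors. Let $\Sigma$ be the affine span of these points.

By (2.3) and (4.4),

$$\int_{B_{13}}(y-x_i)\cdot P(y-x_i)\,d\mu(y)\le C\mathcal E\qquad(0\le i\le m).$$

Since $P\ge0$, the same bound holds with $x_i-x_0$ in place of $y-x_i$. Hence $\int_{B_{13}}\tau\,d\mu\le C\mathcal E$. Applying (2.4) on $B_6(x_0)$ completes the proof of (4.5).

For $y\in B_4$ we have $\Theta(y,1/q)\ge\Theta(y,10)\ge c\sigma$. If $b(y)\le c_0$ and $c_0$ is small, then $\Theta(y,q)\ge c\sigma/2$, because $\theta\le\sigma$. If in addition $|y'|>2q$, the ball $B_q(y)$ contributes at least $c\sigma q^n/2$ to (4.5). This contradicts (4.2) for small $q$. Chebyshev's inequality now gives (4.6). $\square$

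The estimate (4.5) is not sufficient, because $\mathcal E$ may add up over the scales to a multiple $D$ of the total mass. The next lemma gains a power of $\kappa$.

**Lemma 4.2.** *There is an affine $m$-plane $\Sigma_*$ whose distance function $d$ has the following properties. If $y\in B_{n\kappa}$ and $b(y)\le c_0$, then $d(y)\le3q$. Moreover,*

$$\mu\big(B_{n\kappa}\cap\{d>3q\}\big)\le C\mathcal E,\qquad\int_{B_{n\kappa}\cap\{d\le\kappa^n\}}d^2\,d\mu\le C\kappa^{n+2}\mathcal E.\tag{4.7}$$

*Proof.* Use orthonormal coordinates $(y',z)\in\mathbb R^2\times\mathbb R^m$ in which $\Sigma=\{y'=0\}$ and $z(0)=0$. By Lemma 4.1 the origin is within $2q$ of $\Sigma$. Let $\omega(y')$ be a cutoff function that equals one for $|y'|\le2q$, vanishes for $|y'|\ge3q$, and has $|\nabla\omega|\le C/q$.

Let $\phi=\phi(z)\in C_c^\infty(\{|z|<3\})$. We use in (2.1) the fields

$$\omega\phi\,\mathbf e_\alpha\qquad\text{and}\qquad\omega\,(y_i'\nabla\phi-\phi\,\mathbf e_i),$$

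where $\mathbf e_\alpha$ is a tangential and $\mathbf e_i$ a normal coordinate vector. For the second field, the antisymmetric term $\nabla\phi\otimes\mathbf e_i-\mathbf e_i\otimes\nabla\phi$ drops out since $T$ is symmetric. The terms containing $\nabla\omega$ are controlled by (4.6), and the tangential block of $P$ by (4.5). We obtain

$$\Big|\int\omega\nabla\phi\,d\mu\Big|\le\frac{C\mathcal E}q\|\phi\|_{C^1},\qquad\Big|\int\omega\,y'\Delta\phi\,d\mu\Big|\le\frac{C\mathcal E}q\|\phi\|_{C^2}.\tag{4.8}$$

Let $\eta_q\ge0$ be a standard mollifier of radius $q$ on $\mathbb R^m$. For $|z|\le2$ set

$$\rho(z)=\int\eta_q(z-z(y))\,\omega\,d\mu(y),\qquad h(z)=\frac1{\bar\rho}\int\eta_q(z-z(y))\,\omega\,y'\,d\mu(y),$$

where $\bar\rho$ is the mean of $\rho$ over $\{|z|\le2\}$. By (4.2), (4.3) and (4.6), $c\sigma\le\bar\rho\le C\sigma$.

Apply (4.8) to translates of $\eta_q$ and of its first derivatives. Using (4.2), we find on $\{|z|\le2\}$ that

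$$|\rho-\bar\rho|\le Cq^{-n}\mathcal E\le C\beta\sigma,\qquad\|\Delta h\|_{C^1}\le Cq^{-n-2}\beta^2\le C\beta .$$

By (4.5) and the Cauchy–Schwarz inequality, $\|h\|_{L^1}\le C\beta$. Interior estimates for the Laplacian give

$$\|h\|_{C^2(\{|z|\le1\})}\le C\beta.\tag{4.9}$$

Let $\mathcal C=\{|z|\le1,\ |y'|\le2q\}$. For $x=(x',z)\in\mathcal C$,

$$\bar\rho\,(h(z)-x')=\int\eta_q(z-z(y))\,\omega\,(y'-x')\,d\mu(y)+(\rho(z)-\bar\rho)x'.$$

The integrand is supported in $B_{6q}(x)$. The Cauchy–Schwarz inequality, (2.4) and (4.4) yield

$$|h(z)-x'|^2\le Cq^2\Big(\frac1{\sigma q^m}\int_{B_{12q}(x)}\tau\,d\mu+b(x)+\beta^2\Big).$$

Integrating in $x$, and using Fubini's theorem with (4.3) and (4.5), we get

$$\int_{\mathcal C}|y'-h(z)|^2d\mu\le Cq^2\mathcal E.\tag{4.10}$$

Let $\Sigma_*$ be the tangent plane to the graph of $h$ at $z=0$. On $B_{n\kappa}$, (4.9) gives

$$d\le|y'|+C\beta\le|y'|+q,\qquad d\le|y'-h(z)|+C\kappa^2\beta .$$

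The first inequality and Lemma 4.1 prove the first two assertions. To estimate the integral in (4.7), use the second inequality, (4.10) and (4.3) where $|y'|\le2q$. Elsewhere use $d\le\kappa^n$ and (4.6). The integral is at most

$$C(q^2+\kappa^{m+4}+\kappa^{2n})\mathcal E\le C\kappa^{n+2}\mathcal E.\qquad\square$$

**Lemma 4.3.** *Let $J$ be a cube of side $\kappa$ such that $B_{\delta\kappa}\subset J$ and*

$$\mu\big(\{y\in J:\operatorname{dist}(y,\partial J)\le q\}\big)\le q^{1/2}\mu(B_1).$$

*Then $J$ is taut.*

*Proof.* Choose $\psi\in C^1_c(\operatorname{int}J)$ with $0\le\psi\le1$, $|\nabla\psi|\le C/q$, and $\psi=1$ on the part of $J$ outside the layer above. Let $\xi$ be a unit vector, and let $\xi'$ be its component normal to $\Sigma$. Since $0\le P\le2I$,

$$\xi\cdot T\xi\ge\xi'\cdot T\xi'-C\sqrt\tau .$$

Taking $X=\psi\,(\xi'\cdot y')\,\xi'$ in (2.1) and using (4.5), we find

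$$\Big|\int\psi\,\xi'\cdot T\xi'\,d\mu\Big|\le\frac Cq\int_{B_1}|y'|\,d\mu\le\frac{C\beta\sigma}q .$$

Also $\int_{B_1}\sqrt\tau\,d\mu\le C\beta\sigma$. Adding the contribution of the layer gives

$$\int_J\xi\cdot T\xi\,d\mu\ge-Cq^{1/2}\sigma\ge-C\kappa^{2n}\sigma .$$

By (4.3), $\mu(J)\ge(\delta\kappa)^{n-2}\sigma$. The lemma follows for large $K$. $\square$

We now prove the local Pohozaev inequality. Smaller taut cubes are removed from its right side.

**Lemma 4.4.** *Let $J$ be a cube of side $\kappa$ containing $0$. Let $U\subset J$ be a finite disjoint union of taut cubes of side at most $q\kappa$. Set $G=\{y:B_{\delta\kappa}(y)\subset J,\ b(y)\le c_0\}$. Then*

$$2\lambda_*\zeta(G)\le\mu(J\setminus U)+C\delta^{-2}\lambda_*\kappa^n\mathcal E.$$

*Proof.* Put $r_0=q\kappa^{-n}$, $r_1=\kappa^{3n}$ and $r_2=\kappa^n$, so that $\log(r_1/r_0)=\lambda_*$. Define

$$a(s)=\begin{cases}0,&s\le r_0,\\ s/r_0-1,&r_0\le s\le2r_0,\\ 1,&2r_0\le s\le r_1,\\ (r_1/s)^{1/2},&s\ge r_1,\end{cases}\qquad\lambda(s)=\int_s^\infty a(t)\,\frac{dt}t .$$

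Then $\lambda\ge2a$ everywhere, $\lambda_*\le\lambda(0)\le\lambda_*+2$, and $\lambda(r_2/2)\le C\kappa^n$.

We use two smooth cutoff functions with values in $[0,1]$. The first, $\omega(s)$, equals one for $s\le r_2/2$, vanishes for $s\ge r_2$, and has $|\omega'|\le C/r_2$. The second, $\phi(y)$, equals one where $\operatorname{dist}(y,J^c)\ge\frac34\delta\kappa$, vanishes where $\operatorname{dist}(y,J^c)\le\frac12\delta\kappa$, and has $|\nabla\phi|\le C/(\delta\kappa)$.

Let $\pi$ be the orthogonal projection onto $\Sigma_*$. Set $v=y-\pi(y)$ and $\chi=\phi\circ\pi$, and take

$$X=\chi^2\,\omega(d)\,\lambda(d)\,v .$$

This field is $C^1$. It is supported in the interior of $J\subset B_{n\kappa}$, since $r_2\le\delta\kappa/4$.

Let $\mathbf n=v/d$, let $\mathbf t$ be a unit vector normal to both $\Sigma_*$ and $\mathbf n$, and set $S=\chi^2\omega a\,\mathbf t\otimes\mathbf t$. With $\tau_*=\tau_{\Sigma_*}$, a direct computation gives

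$$T:\nabla X=\chi^2\omega(\lambda-a)(2w+\tau_*)+S:T+\chi^2\omega'\lambda d\;\mathbf n\cdot T\mathbf n-2\chi\omega\lambda\,v\cdot P\nabla\chi .\tag{4.11}$$

Since $\nabla\chi$ is tangent to $\Sigma_*$,

$$2\chi|v\cdot P\nabla\chi|\le\tfrac12\chi^2\tau_*+4d^2|\nabla\chi|^2 .$$

The term containing $\tau_*$ is absorbed by the first term of (4.11), because $\lambda-a\ge\lambda/2$. By (4.7),

$$\int_J\omega\lambda d^2|\nabla\chi|^2d\mu\le C\delta^{-2}\lambda_*\kappa^n\mathcal E .$$

The third term of (4.11) is bounded by $C\kappa^n$ and supported in $J\cap\{d>3q\}$. By (4.7) its integral is at most $C\kappa^n\mathcal E$ in absolute value.

On $G$ we have $d\le3q\le r_0$, so $\chi=\omega=1$, $a=0$ and $\lambda\ge\lambda_*$ there. Hence (2.1) gives

$$2\lambda_*\zeta(G)\le-\int_JS:T\,d\mu+C\delta^{-2}\lambda_*\kappa^n\mathcal E.\tag{4.12}$$

On $J\setminus U$ we use $-S:T\le1$. To treat $U$, note that $S$ is nonnegative, has trace at most one, and has Lipschitz constant at most $C/r_0$. Let $J'$ be one of the cubes of $U$. Freezing $S$ at a point of $J'$ and using tautness, we get

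$$-\int_{J'}S:T\,d\mu\le\big(\kappa^n+Cq\kappa/r_0\big)\mu(J')\le C\kappa^n\mu(J').$$

Only cubes meeting $\{d\ge r_0\}$ contribute, and these lie in $\{d>3q\}$. By (4.7) their total measure is at most $C\mathcal E$. Inserting these bounds in (4.12) proves the lemma. $\square$

*Proof of Proposition 3.1.* Take

$$\gamma_0=\frac1{2A(2n+6)},\qquad K=\lceil L^{\gamma_0}\rceil,$$

so that $D\le K$. Let $R_j=q^jR$, and let $N$ be the largest integer with $R_{N+1}\ge r$. Below, $o(1)$ refers to $L\to\infty$ with $n$ and $\delta$ fixed. Since $Dq^{-2n-5}\le K^{A(2n+6)}=O(L^{1/2})$, we have

$$\lambda_*N\ge(1-\delta-o(1))L,\qquad Dq^{-2n-5}=o(N),\qquad\lambda_*\kappa^2D=o(1).\tag{4.13}$$

Let $O'$ be the $R/2$-neighborhood of $Z$. For $y\in O'$ and $1\le j\le N$ set

$$b_j(y)=\log\frac{\Theta(y,R_{j-1})+\theta}{\Theta(y,R_{j+1})+\theta}.$$

These functions are nonnegative, and their sum telescopes:

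$$\sum_{j=1}^Nb_j(y)\le2D.\tag{4.14}$$

Choose a vector at random, uniformly in $[0,\kappa R]^n$. Let $\mathcal D_j$ be the grid of cubes of side $\kappa R_j$, translated by this vector. The grids are nested because $1/q$ is an integer. Let $\Gamma_j$ be the union of the faces of the cubes in $\mathcal D_j$.

Let $G_j$ be the set of $x\in Z$ satisfying the following four conditions:

a) $b_j(x)\le q^{2n+5}$;

b) $\int_{B_{4R_j}(x)}b_j\,d\mu\le q^{2n+4}R_j^m\,\Theta(x,R_{j+1})$;

c) $\operatorname{dist}(x,\Gamma_j)\ge\delta\kappa R_j$;

d) $\mu\big(B_{R_j}(x)\cap\{\operatorname{dist}(\cdot,\Gamma_j)\le qR_j\}\big)\le q^{1/2}\mu(B_{R_j}(x))$.

We first show that these sets carry most of the bulk measure of $Z$. By (4.14), each $x\in Z$ violates a) for at most $2Dq^{-2n-5}=o(N)$ values of $j$.

Suppose that $x$ satisfies a) but not b). After rescaling by $R_j$ about $x$, condition (4.1) holds. So (2.3) and (4.4) give

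$$\zeta(B_{R_j}(x))\le Cq^{2n+5}R_j^m\,\Theta(x,R_{j+1})\le Cq\int_{B_{4R_j}(x)}b_j\,d\mu .$$

Summing over a maximal $R_j$-separated set of such points shows that the set of all such points has $\zeta$-measure at most $Cq\int_{O'}b_j\,d\mu$.

For fixed $x$ and $j$, condition c) fails with probability at most $2n\delta$. By Markov's inequality, d) fails with probability at most $2nq^{1/2}/\kappa\le\delta$. We can therefore fix the translation so that

$$\sum_{j=1}^N\zeta(G_j)\ge(1-C\delta-o(1))\,N\zeta(Z)-CqD\,\mu(O).\tag{4.15}$$

We next bound this sum from above. Let $\mathcal F_j$ be the finite family of cubes in $\mathcal D_j$ that meet $G_j$. For each $J\in\mathcal F_j$ choose $x_J\in J\cap G_j$. After rescaling by $R_j$ about $x_J$, conditions (4.1) and (4.2) and the hypotheses of Lemma 4.3 hold. Thus every cube in $\mathcal F_j$ is taut.

Let $U_j$ be the union of the cubes in $\mathcal F_j\cup\dots\cup\mathcal F_N$, and let $U_{N+1}=\emptyset$. For $J\in\mathcal F_j$, nestedness shows that $J\cap U_{j+1}$ is a finite disjoint union of taut cubes of side at most $q\kappa R_j$. By a), c) and Lemma 4.4,

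$$2\lambda_*\zeta(G_j\cap J)\le\mu(J\setminus U_{j+1})+C\delta^{-2}\lambda_*\kappa^n\int_{B_{4R_j}(x_J)}b_j\,d\mu.\tag{4.16}$$

A point $y$ lies in at most $C(\delta\kappa)^{-m}$ of the balls $B_{4R_j}(x_J)$ with $J\in\mathcal F_j$. Indeed, the corresponding balls $B_{\delta\kappa R_j}(x_J)$ are disjoint and contained in $B_{5R_j}(y)$. By (4.3), each has measure at least $c(\delta\kappa)^m\mu(B_{5R_j}(y))>0$.

Summing (4.16) over $J\in\mathcal F_j$ therefore gives

$$2\lambda_*\zeta(G_j)\le\mu(U_j\setminus U_{j+1})+C\delta^{-n}\lambda_*\kappa^2\int_{O'}b_j\,d\mu .$$

The sets $U_j\setminus U_{j+1}$ are disjoint subsets of $O$. By (4.13) and (4.14),

$$2\lambda_*\sum_{j=1}^N\zeta(G_j)\le(1+o(1))\,\mu(O).$$

Combining this with (4.15), (4.13) and $q\le\kappa^2$, we obtain

$$2L\,(1-C\delta-o(1))\,\zeta(Z)\le(1+o(1))\,\mu(O).$$

Here $C$ depends only on $n$. Replacing $\delta$ by a small multiple of itself and taking $L_0$ large completes the proof. $\square$
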